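\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}\def\PSL{\mathrm{PSL}}
\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}\def\Irr{\mathrm{Irr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{Scott's formula and the random Fuchsian generation\\ of the finite linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the homomorphisms from an arbitrary cocompact oriented Fuchsian group
$\Gamma$, of measure $\mu$, to $\GL_n(q)$, $\SL_n(q)$ and their projective images.
For $n$ large and every $q$ their number is $q^{(\mu+1)n^2+O(1)}$, and almost all
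of them are irreducible. Except possibly for finitely many pairs $(\Gamma,q)$,
almost all those to $\PSL_n(q)$ are surjective. We also obtain an asymptotic
converse of Scott's formula, valid over every finite field.
\end{abstract}

\section{Introduction}

A cocompact oriented Fuchsian group is a group with a presentation
\begin{equation}\label{Gamma}
\Gamma=\big\langle y_1,z_1,\dots,y_\gamma,z_\gamma,x_1,\dots,x_r \;\big|\;
x_i^{a_i}=1,\ [y_1,z_1]\cdots[y_\gamma,z_\gamma]\,x_1\cdots x_r=1\big\rangle ,
\end{equation}
where $2\le a_1\le\dots\le a_r$ and the measure
$\mu=2\gamma-2+\sum(1-1/a_i)$ is positive. Liebeck and Shalev \cite{LS1} proved that
there are $(n!)^{\mu+1+o(1)}$ homomorphisms from $\Gamma$ to $\mathrm{Sym}(n)$, and that
almost all of them have image containing $\mathrm{Alt}(n)$. In \cite{LS2} they
obtained the analogous results for the classical groups when the genus $\gamma$ is at
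least $2$. This left the genera $0$ and $1$, and so all triangle groups.
Our aim is to treat every $\Gamma$ for the linear groups, uniformly in $q$.

The starting point is the method of Pellegrini, Tamburini and Vsemirnov \cite{PTV} in
dimension $4$. They apply Scott's formula \cite{Sc} to the similarity invariants of the
generators, and then exclude the maximal subgroups class by class. In \cite{PTV} the
formula tells which generators cannot exist, and when they are rigid. In Section
\ref{scott} we turn it into an upper bound for the number of ways in which a
representation can be extended by another one.

In Section \ref{canonical} we bound the character values of $x\in\GL_n(q)$ in terms of
its canonical form. Let $d(x)$ be the largest dimension of an eigenspace of $x$ over the
algebraic closure of $\F_q$. By Theorem \ref{bound}, every irreducible character satisfies
$$|\chi(x)|\le \big(4\chi(1)\big)^{(d(x)+4\log_q n)/n},$$
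with no restriction on $n$, $q$ or $x$. Section \ref{order} gives a version for the
elements of bounded order. With the exponent $d(x)/n$, the character sum which counts
tuples with product $1$ is dominated by the linear characters as soon as the numbers
$d(x_i)$ satisfy Scott's inequality with a small margin. This count is made in Section
\ref{number}.

Next we follow Aschbacher's Theorem \cite{A}. The class $\mathcal C_1$ of the reducible
subgroups is considered in Section \ref{C1}, and the other classes in Section
\ref{others}. Both sections use Scott's formula: the first for a unipotent radical,
the second for a Lie algebra.

The precise statements of our main results are Theorems \ref{converse}, \ref{count} and
\ref{generation}, in the last Section. For $n$ large they say the following.

\smallskip
$\bullet$ If conjugacy classes $C_1,\dots,C_r$ of $\GL_n(q)$ satisfy
$\prod\det C_i=1$ and $\sum d(C_i)\le(r-2-\varepsilon)n$, then they contain the expected
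number of tuples with product $1$, and almost all of these are irreducible.

\smallskip
$\bullet$ For every $\Gamma$ and every $q$ there is an asymptotic formula for
$|\Hom(\Gamma,\GL_n(q))|$. For $S=\GL_n(q),\SL_n(q),\PGL_n(q),\PSL_n(q)$ we have
$|\Hom(\Gamma,S)|=q^{(\mu+1)n^2+O(1)}$.

\smallskip
$\bullet$ A random homomorphism from $\Gamma$ to $\PSL_n(q)$ is onto with probability
at least $1-q^{-\mu n/5}$, unless $\Gamma$ is one of $22$ listed groups and $q$ is below
an absolute constant.

\smallskip
Thus the counting problem is completely solved for the linear groups. For the
finitely many excluded pairs $(\Gamma,q)$ we prove irreducibility but not surjectivity.
We do not treat the other classical groups.

The closest earlier work is the following; see also the survey \cite{B}. Liebeck, Shalev
and Tiep \cite{LST} obtained results on counting and random generation in small genus, under
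a lower bound on $\mu$ and for $q$ large. Larsen, Taylor and Tiep \cite{LTT} proved
the asymptotic formula for $|\Hom(\Gamma,\GL_n(q))|$ when $\Gamma$ is outside a finite
list of exceptions and $q$ is sufficiently large and prime to $a_1\cdots a_r$.
Theorem \ref{count} removes these three restrictions.

Our character bound is a linear analogue of that of Fomin and Lulov \cite{FL}.
The exponent $d(x)/n$ appears in \cite{BLST}, for elements whose centralizer lies in a
split Levi subgroup and with a factor depending on $n$. Bounds for arbitrary elements,
with a much weaker exponent, are in \cite{LT}. Sorting the characters by level is an idea of
\cite{GLT}, and summing over all elements of a given order comes from \cite{LS1,MP}.
Over algebraically closed fields, the converse of Scott's formula is the subject of the
Deligne--Simpson problem (see \cite{CS}), and exact counts for generic semisimple classes are
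in \cite{HLR}.

No computer calculations are needed. The classification of the finite simple groups
enters only through two results quoted in Section \ref{others}.

\section{Scott's formula and counting}\label{scott}

Throughout, $G=\GL_n(q)$ has centre $Z$ and natural module $V$, and $\F$ is the algebraic
closure of $\F_q$. We fix $\gamma,r\ge0$ and set $s=2\gamma-2+r$. A \emph{tuple} in a group
is a sequence $\x=(y_1,z_1,\dots,y_\gamma,z_\gamma,x_1,\dots,x_r)$ of its elements. We call
$H$ the subgroup generated by the entries, and put
$$w(\x)=[y_1,z_1]\cdots[y_\gamma,z_\gamma]\,x_1\cdots x_r,\qquad [y,z]=yzy^{-1}z^{-1}.$$
A \emph{solution} is a tuple with $w(\x)=1$. If $f_1,\dots,f_r$ are class functions on a
finite group $L$, the classical formula of Frobenius gives
\begin{equation}\label{Frob}
T_L(f):=\sum_{w(\x)=1}\prod_i f_i(x_i)=
|L|^{2\gamma-1}\sum_{\psi\in\Irr(L)}\psi(1)^{-s}\prod_i\sum_{x\in L}f_i(x)\psi(x).
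\end{equation}

Let $U$ be a finite dimensional $H$-module. For $u\in U^{2\gamma+r}$ multiply the entries of
$\x$ by those of $u$, in $U\rtimes H$, and write $w(u\x)=\Phi(u)w(\x)$. Then
$\Phi:U^{2\gamma+r}\to U$ is linear. The next Lemma is the core of Scott's argument \cite{Sc}.

\begin{lemma}\label{Phi}
Let $N=U^{2\gamma}\times[U,x_1]\times\dots\times[U,x_r]$. Then $\Phi(N)\supseteq[U,H]$.
\end{lemma}
\begin{proof}
Let $\psi$ be a linear form vanishing on $\Phi(N)$, and let $H_0$ be its stabilizer in $H$.
We show, from left to right, that all entries lie in $H_0$. Consider a factor of $w(\x)$
and let $p\in H_0$ be the product of the preceding ones. If the factor is $x_i$, then
$\Phi(N)\supseteq p(1-x_i)U$, whence $x_i\in H_0$. If it is $[y,z]$, then $\Phi(N)$ contains
$p(1-yzy^{-1})U$ and $py(1-zy^{-1}z^{-1})U$. So $H_0$ contains $z'=yzy^{-1}$ and
$y(zy^{-1}z^{-1})y^{-1}=z'y^{-1}z'^{-1}$, hence also $y$ and $z$.
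\end{proof}

Suppose that $\gamma=0$, $n>1$, and that $\x$ is an irreducible solution in $G$. For $U=V$, the
kernel of $\Phi$ on $N$ contains the vectors $((1-x_i)v)_i$, which form a space of
dimension $n$. So we recover Scott's inequality
\begin{equation}\label{ineq}
\sum_i\dim\ker(x_i-1)\le(r-2)n .
\end{equation}

For a parabolic subgroup $P=U\rtimes L$ of $G$ and a class function $f$ on $G$, the function
$f^U(l)=\sum_{u\in U}f(ul)$ is a class function on $L$.

\begin{lemma}\label{lifts}
Let $P=U\rtimes L$ be the stabilizer of a $k$-dimensional subspace, and let $f_i\ge0$ be class
functions on $G$. Let $\x$ be a solution in $L=\GL_k(q)\times\GL_{n-k}(q)$, and call $A$, $B$
the corresponding $H$-modules of dimensions $k$, $n-k$. Then the sum of
$\prod f_i(x_i')$, over the solutions $\x'$ in $P$ which project onto $\x$, is at most
$$|U|^{2\gamma-1}\,|\Hom_H(A,B)|\,\prod_i f_i^U(x_i).$$
\end{lemma}
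\begin{proof}
These solutions are the tuples $u\x$ with $\Phi(u)=0$. The weight $\prod f_i(u_ix_i)$ is constant on the
cosets of $N$, and its sum over all $u$ is $|U|^{2\gamma}\prod f_i^U(x_i)$. By Lemma \ref{Phi},
$\ker\Phi$ contains at most a fraction $1/|[U,H]|$ of each coset. Finally $U=\Hom(B,A)$, so
that $U/[U,H]$ is dual to $\Hom_H(A,B)$.
\end{proof}

\section{Canonical forms and character values}\label{canonical}

Let $x\in G$. For each eigenvalue $\alpha\in\F$, let $\kappa(\alpha)$ be the partition formed by
the sizes of the Jordan blocks of $x$ relative to $\alpha$. It depends only on the minimal
polynomial $f$ of $\alpha$ over $\F_q$, and we also write $\kappa(f)$. The parts of all the conjugate
partitions $\kappa(\alpha)'$, listed as $m_1,m_2,\dots$, will be called the \emph{columns} of $x$.
Their sum is $n$ and their maximum is $d(x)$.

We use the symmetric functions $p_k,h_k,s_\lambda$ of \cite{M}, and set
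$b(\kappa)=\sum(i-1)\kappa_i$. Define a linear map $c_\kappa(\,\cdot\,;t)$ by
$c_\kappa(s_\lambda;t)=t^{b(\kappa)}K_{\lambda\kappa}(t^{-1})$, where $K_{\lambda\kappa}$ is the
Kostka--Foulkes polynomial (zero if $|\lambda|\ne|\kappa|$). We need two facts, from
\cite[II.4, III.3, III.4, III.6]{M}.

\smallskip
(K1) The polynomial $c_\kappa(s_\lambda;t)$ has non-negative integer coefficients. Its value at $1$ is at
most the number of standard tableaux of shape $\lambda$.

\smallskip
(K2) $c_\kappa(h_{k_1}\cdots h_{k_l};t)$ is the sum of the Hall polynomials
$g^\kappa_{\pi^1\cdots\pi^l}(t)$ with $|\pi^i|=k_i$. Such a polynomial is zero unless $s_\kappa$ occurs in
$s_{\pi^1}\cdots s_{\pi^l}$, and it has degree at most $b(\kappa)-\sum b(\pi^i)$.

\smallskip
Take a set of variables $X_f$ for each monic irreducible polynomial $f$ over $\F_q$ with
$f(0)\neq0$. On the tensor product of the corresponding rings of symmetric functions, let
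$c_x=\bigotimes_f c_{\kappa(f)}(\,\cdot\,;q^{\deg f})$. For a character $\xi$ of $\F_{q^e}^*$,
define a ring homomorphism $\theta_\xi$ by
$$\theta_\xi(p_k)=\sum_{\alpha\in\F_{q^{ke}}^*}\xi(\mathrm N\alpha)\,
p_{ke/\deg f_\alpha}(X_{f_\alpha}).$$
Here $\mathrm N$ is the norm to $\F_{q^e}$ and $f_\alpha$ is the minimal polynomial of $\alpha$.

A \emph{label} is a finite family of triples $(e_i,\xi_i,\lambda^i)$, where $\xi_i$ is a character of
$\F_{q^{e_i}}^*$ whose Frobenius orbit has length $e_i$, $\lambda^i$ is a non-empty partition,
and $\sum e_i|\lambda^i|=n$. Green's Theorem \cite{G} is stated in \cite[IV.4, IV.6]{M}, with
conjugate partitions. It says that, for a suitable sign,
\begin{equation}\label{Green}
R(x)=\pm\, c_x\Big(\prod_i\theta_{\xi_i}(s_{\lambda^i})\Big)
\end{equation}
is a character of $G$. The irreducible characters correspond to the labels in which the
orbits of the $\xi_i$ are distinct, and the union of labels corresponds to parabolic induction.
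Moreover
\begin{equation}\label{hook}
R(1)=\prod_{l=1}^n(q^l-1)\,\prod_i\frac{q^{e_ib(\lambda^i)}}{\prod_h(q^{e_ih}-1)},
\end{equation}
where $h$ runs over the hook lengths of $\lambda^i$. From now on $R$ denotes the character of a label.

For a composition $\nu$ of $n$ set $D(\nu)=(n^2-\sum\nu_i^2)/2$. Let $\nu(R)$ consist of the parts
of all the $\lambda^i$, those of $\lambda^i$ being repeated $e_i$ times. We write
$$D=D(\nu(R)),\qquad j=n-\max\nu(R),$$
and call $j$ the \emph{level} of $R$. The right hand side of \eqref{hook} has degree $D$ in $q$,
and $\prod_{l\ge1}(1-q^{-l})>1/4$. Also $\sum\nu_i^2\le n\max\nu_i$. Hence
\begin{equation}\label{degree}
R(1)\ge q^D/4,\qquad D\ge nj/2 .
\end{equation}

\begin{lemma}\label{table}
Given $R$ and $x$, there is a matrix $(a_{ic})$ of non-negative integers, whose column sums are the
columns $m_c$ of $x$ and whose row sums $\nu_i$ satisfy $D(\nu)\le D$, such that
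$$|R(x)|\le n^{2j}q^E,\qquad E=\frac12\Big(\sum_c m_c^2-\sum_{i,c}a_{ic}^2\Big).$$
\end{lemma}
\begin{proof}
{\bf Step 1.} Expand each $s_{\lambda^i}$ by the Jacobi--Trudi determinant. The partitions $\lambda^i$
have altogether at most $j+1\le n$ parts. So $R(x)$ is a signed sum of at most $(j+1)!\le n^j$ terms
$$\tau=c_x\Big(\prod_l\theta_{\xi_l}(h_{k_l})\Big),$$
where now the $\xi_l$ may be repeated. Let $\nu$ be the composition in which $k_l$ occurs $e_l$ times.
Every term of the determinant for $s_\lambda$ is indexed by a partition which dominates $\lambda$.
Hence $D(\nu)\le D$ and $\max\nu\ge n-j$.

\smallskip
{\bf Step 2.} Define
$$\Psi(t)=\sum_{(k_{i\alpha})}\ \prod_\alpha c_{\kappa(\alpha)}\Big(\prod_i h_{k_{i\alpha}};t\Big).$$
The sum is over the matrices of non-negative integers, with columns indexed by the eigenvalues of $x$,
which have row sums $\nu_i$ and column sums $|\kappa(\alpha)|$. We claim that $|\tau|\le\Psi(q)$.

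Fix a character $\xi$ of $\F_{q^e}^*$ and a polynomial $f$. Write $\deg f=vd'$ and $e=ve'$, where
$v=\gcd(e,\deg f)$. Over $\F_{q^e}$, $f$ has $v$ irreducible factors, of degree $d'$. Let
$\zeta_1,\dots,\zeta_v$ be the values of $\xi$ at the products of their roots. The roots of $f$
contribute to $\theta_\xi(p_k)$ only if $k=d'l$, and their contribution is
$d'(\zeta_1^l+\dots+\zeta_v^l)\,p_{le'}(X_f)$. Since $\sum h_kz^k=\exp\sum p_kz^k/k$, we get
\begin{equation}\label{series}
\sum_k\theta_\xi(h_k)z^k=\prod_f\prod_{o=1}^{v}\ \sum_{k\ge0}\zeta_o^k\,z^{d'k}\,h_k(X_f^{e'}).
\end{equation}
Substituting \eqref{series} in $\tau$, we obtain a sum over the choices of an integer $k$ for each triple
$(l,f,o)$.

To such a choice we attach a matrix $(k_{i\alpha})$. Consider the block formed by the $e_l$ rows
belonging to $l$ and by the roots of $f$. Shifting cyclically both its rows and its columns, we split it into $v$
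orbits. Each orbit meets each row in $d'$ places and each column in $e'$ places. We fill the $o$-th orbit
with the chosen $k$. Different choices give different matrices, and a choice which contributes to $\tau$
gives a matrix with the required row and column sums.

The coefficient of $s_\lambda$ in $h_k(X^{e'})$ is the trace of a cyclic permutation on the
multiplicity space of $s_\lambda$ in $h_k^{e'}$. So its absolute value is at most the coefficient
of $s_\lambda$ in $h_k^{e'}$. This comparison is preserved by products, because the
Littlewood--Richardson coefficients are non-negative. By (K1), the factor relative to $f$ in our summand
has therefore absolute value at most
$$c_{\kappa(f)}\Big(\prod h_k^{e'};q^{\deg f}\Big)\le c_{\kappa(f)}\Big(\prod h_k^{e'};q\Big)^{\deg f}.$$
The product over $f$ of the right hand sides is the term of $\Psi(q)$ indexed by our matrix. The claim follows.

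\smallskip
{\bf Step 3.} By (K1), $\Psi$ has non-negative coefficients and
$$\Psi(1)\le\sum_{(k_{i\alpha})}\prod_\alpha\frac{|\kappa(\alpha)|!}{\prod_i k_{i\alpha}!}
=\frac{n!}{\prod_i\nu_i!}\le n^j .$$
It remains to bound its degree. Suppose that $s_\kappa$ occurs in $\prod_i s_{\pi^i}$. Then
$s_{\kappa'}$ occurs in $\prod_i s_{(\pi^i)'}$. Hence $\kappa'=\sum_i a^i$, where $a^i$ is the exponent vector of a
monomial of $s_{(\pi^i)'}$. As $(\pi^i)'$ dominates the decreasing rearrangement of $a^i$, the sum of
the squares of the entries of $a^i$ is at most that of $(\pi^i)'$. Since
$2b(\kappa)=\sum_c(\kappa'_c)^2-|\kappa|$, it follows that
$$b(\kappa)-\sum_i b(\pi^i)\le\frac12\Big(\sum_c(\kappa'_c)^2-\sum_{i,c}(a^i_c)^2\Big).$$
Now use (K2) for each eigenvalue, and juxtapose the matrices $(a^i_c)$. We get $\deg\Psi\le E$ for some matrix as in
the statement. Thus $|\tau|\le n^jq^E$, and we take the largest $E$ arising from the terms $\tau$.
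\end{proof}

\begin{theorem}\label{bound}
For all $R$ and $x$ we have $|R(x)|\le n^{2j}q^{Dd(x)/n}$. In particular, for all $\chi\in\Irr(G)$,
$$|\chi(x)|\le\big(4\chi(1)\big)^{(d(x)+4\log_qn)/n}.$$
\end{theorem}
\begin{proof}
In the notation of Lemma \ref{table}, the Cauchy--Schwarz inequality gives
$\sum_c a_{ic}^2/m_c\ge\nu_i^2/n$. Hence
$$2E=\sum_c m_c\Big(m_c-\sum_i\frac{a_{ic}^2}{m_c}\Big)\le d(x)\Big(n-\sum_i\frac{\nu_i^2}{n}\Big)
\le\frac{2Dd(x)}{n}.$$
The second claim follows from \eqref{degree}.
\end{proof}

\section{Elements of bounded projective order}\label{order}

Set $Y_a=\{x\in G\mid x^a\in Z\}$. In this Section the implied constants depend only on $a$.

\begin{lemma}\label{torsion}
{\rm (i)} For all $R$ we have
$\displaystyle\sum_{x\in Y_a}|R(x)|\le q^{(1-1/a)n^2+O(1)}\,n^{2j}q^{D/a}$.

{\rm (ii)} Some conjugacy class of $G$, contained in $\SL_n(q)$, consists of at least
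$q^{(1-1/a)n^2-O(1)}$ elements $x$ with $x^a=1$.
\end{lemma}
\begin{proof}
Fix $\rho\in\F_q^*$ and suppose $x^a=\rho I$. The Jordan blocks of $x$ relative to $\alpha$ have size at most the multiplicity
of $\alpha$ as a root of $t^a-\rho$. So, allowing zeros, $x$ has exactly $a$ columns. They are indexed by
the roots, counted with multiplicity, and they determine the class of $x$. Put
$$Q=\sum_c m_c^2-n^2/a=\sum_c(m_c-n/a)^2 .$$
By the formula for the orders of centralizers \cite[IV.2]{M}, we have
$4^{-a}q^{\sum m_c^2}\le|C_G(x)|\le q^{\sum m_c^2}$. Hence
\begin{equation}\label{class}
|x^G|=q^{(1-1/a)n^2-Q+O(1)}.
\end{equation}

(i) In Lemma \ref{table} we have $\sum_c a_{ic}^2\ge\nu_i^2/a$, whence $E\le D/a+Q/2$. So the class of $x$
contributes at most $q^{(1-1/a)n^2+O(1)}n^{2j}q^{D/a}\,q^{-Q/2}$. The sum of $2^{-Q/2}$ over all
$(m_c)\in\mathbb Z^a$ is bounded in terms of $a$, and there are $q-1$ choices for $\rho$.

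(ii) Take a permutation matrix with an even number of $a$-cycles and fewer than $2a$ fixed points, and no other cycles.
Then $Q=O(1)$, and we apply \eqref{class}.
\end{proof}

\section{The number of solutions}\label{number}

In this Section and in the next one, $X_1,\dots,X_r$ are unions of conjugacy classes of $G$, and we consider only the
solutions with $x_i\in X_i$. Write $R(X)=\sum_{x\in X}R(x)$. We assume that, for some
$\varepsilon>0$, $K_i>0$, $\delta_i\ge0$ and for all $R$,
\begin{equation}\label{hyp}
|R(X_i)|\le K_i\,n^{2j}q^{\delta_iD},\qquad \delta_1+\dots+\delta_r\le s-\varepsilon .
\end{equation}
Set $K=\prod K_i$. We assume further that $n$ is large in terms of $\gamma,r,\varepsilon$; no condition is
imposed on $q$. If $R$ has level $j\ge1$, then \eqref{degree} and \eqref{hyp} give
\begin{equation}\label{term}
R(1)^{-s}\prod_i|R(X_i)|\le 4^sK\,n^{2rj}q^{-\varepsilon nj/2}\le Kq^{-\varepsilon nj/3}.
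\end{equation}

For $1\le k\le n/2$ and $0\le t\le n/k$, let $P_{k,t}=U_{k,t}\rtimes L_{k,t}$ be the standard
parabolic subgroup with $L_{k,t}=\GL_k(q)^t\times\GL_{n-tk}(q)$. For $\psi\in\Irr(L_{k,t})$, let $R_\psi$
be the character of $G$ obtained by parabolic induction. The case $t=0$ gives the irreducible characters of $G$.

\begin{lemma}\label{levels}
Each $R_\psi$ has level at least $tk/2$. For given $k,t,j$, at most $q^{2j+1}$ characters $\psi$
give level $j$.
\end{lemma}
\begin{proof}
The largest part of $\nu(R_\psi)$ is at most $\max(k,n-tk)$, which gives the first claim. Recall that
$\GL_m(q)$ has at most $q^m$ conjugacy classes. So the second claim is clear if $j\ge n/2$. If $j<n/2$, the
largest part comes from the last factor of $L_{k,t}$, and from a triple with $e_i=1$. There are $q-1$ choices
for $\xi_i$. Deleting this part, we are left with an irreducible character of $\GL_k(q)^t\times\GL_{j-tk}(q)$.
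\end{proof}

\begin{lemma}\label{main}
Let $J$ be the number of $(x_1,\dots,x_r)\in\prod X_i$ with $\prod\det x_i=1$.

{\rm (i)} The number of solutions in $G$ is $|G|^{2\gamma-1}\big((q-1)J+\eta\big)$, with
$|\eta|\le Kq^{-\varepsilon n/4}$.

{\rm (ii)} If all $X_i$ lie in $S=\SL_n(q)$, the number of solutions in $S$ is
$|S|^{2\gamma-1}\big(J+\eta'\big)$, with $|\eta'|\le Kq^{-\varepsilon n/4}$.
\end{lemma}
\begin{proof}
(i) Apply \eqref{Frob}. The irreducible characters of level $0$ are the characters of $G/\SL_n(q)$, and they contribute
$(q-1)J$. By \eqref{term} and Lemma \ref{levels}, the others contribute at most
$K\sum_{j\ge1}q^{2j+1-\varepsilon nj/3}$.

(ii) Apply \eqref{Frob} to $S$. The trivial character contributes $J$. Any other irreducible character
lies under some $\chi\in\Irr(G)$ of positive level. As $G/S$ is cyclic and $|G:ZS|\le n$, the restriction
of $\chi$ is a sum of $e\le n$ distinct $G$-conjugate characters. Together they contribute $e^{2\gamma-1}$ times the term of
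$\chi$ in (i). The extra factor, at most $n^{2\gamma}$, does not affect the estimate.
\end{proof}

\section{Conditions under which $H\le M\in\mathcal C_1$}\label{C1}

\begin{lemma}\label{reducible}
Under assumption \eqref{hyp}, at most $K|G|^{2\gamma-1}q^{-\varepsilon n/4}$ solutions generate a
reducible subgroup of $G$.
\end{lemma}
\begin{proof}
If $H$ is reducible, then $V$ or its dual has an irreducible submodule of dimension $k\le n/2$. The
inverse transpose map preserves \eqref{hyp}, since it transforms $R$ into its complex conjugate. So,
up to a factor $2$, it is enough to consider $V$.

Fix $k$. For class functions $f_i\ge0$ on $\GL_m(q)$, let $I_m(f)$ be the sum of $\prod f_i(x_i)$
over the pairs consisting of a solution in $\GL_m(q)$ and an irreducible submodule of dimension $k$.
Thus $I_m(f)=0$ for $m<k$. If $A$ is irreducible of dimension $k$, a non-zero homomorphism $A\to B$
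is injective, and $A$ has fewer than $q^k$ automorphisms. Hence
$$|\Hom_H(A,B)|\le 1+q^k\cdot\#\{\text{irreducible submodules of $B$ of dimension }k\}.$$
By Lemma \ref{lifts}, with the same notation,
$$I_n(f)\le|G:P|\,|U|^{2\gamma-1}\sum_{\mathbf a}\Big(T_{\GL_{n-k}(q)}(f_{\mathbf a})+q^kI_{n-k}(f_{\mathbf a})\Big).$$
Here $\mathbf a$ runs over all the solutions in $\GL_k(q)$, and $f_{\mathbf a}$ is obtained from the $f_i^U$ by
fixing their first argument at the corresponding entries of $\mathbf a$. The functions $f_{\mathbf a}$ are again non-negative class
functions. So we can iterate, and we obtain
\begin{equation}\label{iterate}
I_n(f)\le\sum_{t\ge1}q^{k(t-1)}\,|G:P_{k,t}|\,|U_{k,t}|^{2\gamma-1}\,T_{L_{k,t}}\big(f^{U_{k,t}}\big).
\end{equation}

Now let $f_i$ be the characteristic function of $X_i$, and drop the indices $k,t$. By Frobenius reciprocity,
$\sum_{l\in L}f_i^U(l)\psi(l)=R_\psi(X_i)/|G:P|$. Also $R_\psi(1)=|G:P|\,\psi(1)$. Thus \eqref{Frob} gives
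$$|G:P|\,|U|^{2\gamma-1}\,T_L(f^U)=|G|^{2\gamma-1}\sum_{\psi\in\Irr(L)}R_\psi(1)^{-s}\prod_iR_\psi(X_i).$$
We sum \eqref{iterate} over $k$ and collect the terms of level $j$. By Lemma \ref{levels} they have
$tk\le2j$. So $j\ge1$, there are at most $4j^2\le q^{3j}$ pairs $(k,t)$, and $q^{k(t-1)}\le q^{2j}$. Using \eqref{term},
we conclude that the number of reducible solutions is at most
$$2K|G|^{2\gamma-1}\sum_{j\ge1}q^{7j+1-\varepsilon nj/3}\le K|G|^{2\gamma-1}q^{-\varepsilon n/4}.\qedhere$$
\end{proof}

\section{Conditions under which $H\le M\notin\mathcal C_1$}\label{others}

From now on $\Gamma$ is as in \eqref{Gamma}. The implied constants depend only on $\Gamma$, and $n$ is large in
terms of $\Gamma$. We call a tuple in $G$ \emph{projective} if $w(\x)$ and all the $x_i^{a_i}$ are scalar.
We call it \emph{bad} if, in addition, $H$ is irreducible and does not contain $\SL_n(q)$.

For a bad tuple, $HZ$ lies in a maximal subgroup $M$ of $HZ\,\SL_n(q)$ which does not contain $\SL_n(q)$.
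By Aschbacher's Theorem \cite{A,KL}, either $M\in\mathcal C_6\cup\mathcal C_7\cup\mathcal S$, or we may enlarge
$M$ to one of the groups of Table \ref{tab}. The orthogonal groups with $q$ even are contained in the symplectic ones.

\begin{table}[h]
\centering
\begin{tabular}{c|l|l|l|c}
Class & $M$ & Conditions & $\bM$ over $\F$ & $q_1$\\ \hline
$\mathcal C_2$ & $\GL_m(q)\wr\mathrm{Sym}(t)$ & $n=mt$, $t\ge2$ & $\GL_m\wr\mathrm{Sym}(t)$ & $q$\\
$\mathcal C_3$ & $\GL_m(q^t).t$ & $n=mt$, $t$ prime & $\GL_m\wr C_t$ & $q$\\
$\mathcal C_4$ & $\GL_m(q)\otimes\GL_t(q)$ & $n=mt$, $2\le t\le m$ & $\GL_m\times\GL_t$ & $q$\\
$\mathcal C_5$ & $Z\,\GL_n(q^{1/t})$ & $t$ prime & $\GL_n$ & $q^{1/t}$\\
$\mathcal C_8$ & $Z\,\mathrm{GU}_n(q^{1/2})$ & $t=2$ & $\GL_n$ & $q^{1/2}$\\
$\mathcal C_8$ & $\mathrm{CSp}_n(q)$ & $t=2$ & $\mathrm{CSp}_n$ & $q$\\
$\mathcal C_8$ & $\mathrm{CO}_n(q)$ & $t=2$, $q$ odd & $\mathrm{CO}_n$ & $q$
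\end{tabular}
\caption{}\label{tab}
\end{table}

We quote two results on the maximal subgroups of the almost simple groups with socle $\PSL_n(q)$. Those in
$\mathcal S$ have order less than $q^{3n}$ or at most $(n+2)!$, by \cite{L}. The number of conjugacy classes of those which do not
contain the socle is bounded by a polynomial in $n$ and $\log q$, by \cite{Ha}. It follows that our groups $M$ lie in $q^{O(n)}$ classes under $G$, and
that $|M|\le q^{O(n\log n)}$ when $M\in\mathcal C_6\cup\mathcal C_7\cup\mathcal S$. For the groups of Table
\ref{tab} we have $|M|\le q^{n^2/t+O(n\log n)}$.

\begin{lemma}\label{small}
Let $t_0=2(2\gamma+r)/\mu$. The number of tuples contained in some $M\in\mathcal C_6\cup\mathcal C_7\cup\mathcal S$,
or in some $M$ of Table \ref{tab} with $t\ge t_0$, is at most $q^{(1+\mu/2)n^2+O(n\log n)}$.
\end{lemma}
\begin{proof}
Each class of subgroups accounts for at most $|G|\,|M|^{2\gamma+r}$ tuples.
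\end{proof}

In the rest of this Section $M$ is in Table \ref{tab}, with $t<t_0$. Thus $|M|\le q^{n^2/2+O(n)}$. There is an
algebraic group $\bM$ over $\F_{q_1}$, described in the Table, such that $M$ is the product of $Z$ and of the image of
$\bM(\F_{q_1})$. Let $\bZ$ be the subgroup of $\bM$ acting by scalars, and let $\m$ be the Lie algebra of $\bM$.

\begin{lemma}\label{classes}
Let $a\in\{a_1,\dots,a_r\}$.

{\rm (i)} The set $\{x\in\bM\mid x^a\in\bZ\}$ is a finite union of sets $\bZ\,x^{\bM^\circ}$, and each of its elements has
a centralizer of dimension at least $(\dim\bM)/a-O(n)$.

{\rm (ii)} $M$ has at most $q^{O(n)}$ conjugacy classes, and $|M\cap Y_a|\le|M|^{1-1/a}q^{O(n)}$.
\end{lemma}
\begin{proof}
(i) In $\GL_m$, an element with scalar $a$-th power has at most $a$ columns. So there are finitely many classes, up to
scalars, and the centralizer has dimension $\sum m_c^2\ge m^2/a$. This settles the rows in which $\bM$ is
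$\GL_n$ or $\GL_m\times\GL_t$.

In a wreath product, a cycle of $x$ of length $e$ on the factors gives an element
of $\GL_m$ with scalar $(a/e)$-th power. The $\bM^\circ$-class of $x$ is determined by its permutation and by the classes of these elements, and each
cycle contributes at least $em^2/a$ to the dimension of the centralizer.

In the last two rows we may rescale $x$ to an isometry, whose order then divides $2a$. Such elements form finitely many classes. In every characteristic, the centralizer of an isometry
has dimension at least $\frac12\dim C_{\GL_n}(x)-O(n)$, by the formulas of \cite[Chapters 3, 4]{LSe}
applied to its unipotent part.

(ii) The classical groups of dimension at most $n$ have $q^{O(n)}$ classes \cite{FG}. This property passes to products
of boundedly many factors, to quotients and to extensions of bounded index. A connected algebraic group of rank $O(n)$ and dimension
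$e$ has $q_1^{e+O(n)}$ points over $\F_{q_1}$. So (i) gives $|C_M(x)|\ge|M|^{1/a}q^{-O(n)}$ for $x\in M\cap Y_a$, and we sum over the
classes.
\end{proof}

\begin{lemma}\label{inM}
The number of bad tuples in $M$ is at most:

{\rm (i)} $|M|^{\mu+1}q^{O(n)}$, if $\gamma\ge1$;

{\rm (ii)} $|M|^{\mu+1+1/a_r}q^{O(n)}$, if $\gamma=0$;

{\rm (iii)} $C^{n^2}|M|^{\mu+1}q^{O(n)}$ in all cases, for some constant $C$ depending only on $\Gamma$.
\end{lemma}
\begin{proof}
(i) Apply \eqref{Frob} to $M$, with the sets $M\cap Y_{a_i}$ and one further set $Z$. As $|\psi(x)|\le\psi(1)$ and
$2\gamma-2\ge0$, each character contributes at most $|M|^{2\gamma-1}q\prod|M\cap Y_{a_i}|$. Now use Lemma
\ref{classes}(ii).

(ii) The entries $x_1,\dots,x_{r-1}$ determine $x_r$ up to a scalar. Again use Lemma \ref{classes}(ii).

(iii) Up to $q^{O(1)}$ choices of scalars, a bad tuple in $M$ comes from an $\F_{q_1}$-point of the variety
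$$\mathcal Y=\{\x\in\bM^{2\gamma+r}\mid w(\x)\in\bZ,\ x_i^{a_i}\in\bZ\}.$$
By Schur's Lemma this point satisfies the open condition
\begin{equation}\label{end}
\dim\End_H(V\otimes\F)\le n .
\end{equation}

First we show that \eqref{end} implies $\dim\m/[\m,H]\le2n+1$. In the first five rows of Table \ref{tab}, $\m$ is self-dual by
the trace form, and it is the sum of at most two submodules which embed in $\End(V\otimes\F)$. So the claim is clear.
In the last two rows, let $*$ denote the adjoint with respect to the form. Then $e\mapsto e-e^*$ is an $H$-homomorphism from the
self-dual module $\End(V\otimes\F)$ to $\m$, and its cokernel has dimension at most $n+1$. The claim follows.

Now let $\mathcal Y_0$ be an irreducible component of $\mathcal Y$ on which \eqref{end} holds somewhere. By Lemma
\ref{classes}(i), a dense open subset of $\mathcal Y_0$ lies in a smooth variety
$$\mathcal W=\bM^{2\gamma}\times\mathcal O_1\times\dots\times\mathcal O_r,\qquad
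\mathcal O_i=\bZ\,x_i^{\bM^\circ},\qquad \dim\mathcal O_i\le(1-1/a_i)\dim\bM+O(n).$$
Choose a point $\x$ of this subset which satisfies \eqref{end}. After right translation, the differential of $w$ at $\x$ is
the map $\Phi$ of Section \ref{scott} for $U=\m$, and the tangent space of $\mathcal W$ contains $N$. By Lemma \ref{Phi}, the
restriction of $w$ to $\mathcal W$ has rank at least $\dim\bM-2n-1$ at $\x$. As $\dim\bZ\le2$, we get
$$\dim\mathcal Y_0\le\dim\mathcal W-\dim\bM+O(n)\le(\mu+1)\dim\bM+O(n).$$

Taking as coordinates the entries of the matrices and of their inverses, $\mathcal Y$ is defined by equations of bounded degree in $O(n^2)$
variables. By B\'ezout's inequality \cite{He}, the sum of the degrees of its components is at most $C^{n^2}$. An affine variety of
dimension $e$ and degree $\delta$ has at most $\delta q_1^e$ points over $\F_{q_1}$. Since $|M|=q_1^{\dim\bM}q^{O(n)}$, the proof is complete.
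\end{proof}

The conditions $\gamma=0$ and $0<\mu\le1/a_r$ hold exactly for the following $22$ sequences $(a_1,\dots,a_r)$:
\begin{equation}\label{list}
\begin{array}{l}
(2,3,c),\ 7\le c\le12;\qquad (2,4,c),\ 5\le c\le8;\qquad (3,3,c),\ 4\le c\le6;\\[2pt]
(2,5,5),\ (2,5,6),\ (2,6,6),\ (3,4,4),\ (4,4,4);\\[2pt]
(2,2,2,3),\ (2,2,2,4),\ (2,2,3,3),\ (2,2,2,2,2).
\end{array}
\end{equation}

\begin{corollary}\label{bad}
There is an absolute constant $q_0$ with the following property. If $\Gamma$ has genus $0$ and is listed in \eqref{list}, suppose $q\ge q_0$.
Then there are at most $q^{(\mu+1-\beta)n^2}$ bad tuples, for some $\beta>0$ depending only on $\Gamma$.
\end{corollary}
\begin{proof}
By Lemma \ref{small} we may assume that $M$ is in Table \ref{tab}, with $t<t_0$. Such an $M$ has at most $|G|/|M|$ conjugates, and
$|M|\le q^{n^2/2+O(n)}$. So the three bounds of Lemma \ref{inM} give respectively at most
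$$q^{(1+\mu/2)n^2+O(n)},\qquad q^{(1+\mu/2+1/(2a_r))n^2+O(n)},\qquad C^{n^2}q^{(1+\mu/2)n^2+O(n)}$$
bad tuples. The first is enough if $\gamma\ge1$, and the second if $\gamma=0$ and $\mu>1/a_r$. The third is enough if $q\ge C^{4/\mu}$.
We take for $q_0$ the largest of these numbers, over the groups in \eqref{list}.
\end{proof}

\section{Positive results}\label{results}

For a conjugacy class $C$ of $G$, we write $d(C)$ and $\det C$ for the common values on its elements.

\begin{theorem}\label{converse}
Let $r\ge3$ and $\varepsilon>0$, and let $n$ be large in terms of $r$ and $\varepsilon$. For any $q$, let $C_1,\dots,C_r$ be
conjugacy classes of $\GL_n(q)$ such that
$$\prod_i\det C_i=1,\qquad \sum_i d(C_i)\le(r-2-\varepsilon)n .$$
Then the number of $(x_1,\dots,x_r)\in C_1\times\dots\times C_r$ with $x_1\cdots x_r=1$ is
$$(1+\eta)\,\frac{|C_1|\cdots|C_r|}{|\SL_n(q)|},\qquad|\eta|\le q^{-\varepsilon n/4}.$$
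The proportion of them which generate a reducible subgroup is at most $2q^{-\varepsilon n/4}$.
\end{theorem}
\begin{proof}
By Theorem \ref{bound}, \eqref{hyp} holds with $\gamma=0$, $K_i=|C_i|$ and $\delta_i=d(C_i)/n$. Here $J=K$, and we apply
Lemmas \ref{main}(i) and \ref{reducible}.
\end{proof}

The constant $r-2$ cannot be increased. Indeed, if the largest eigenspaces are those relative to $1$ and
$\sum d(C_i)>(r-2)n$, there are no irreducible solutions, by \eqref{ineq}.

\begin{theorem}\label{count}
Let $\Gamma$ be a cocompact oriented Fuchsian group, as in \eqref{Gamma}. Let $n$ be large in terms of $\Gamma$, and let $q$ be any prime power.

{\rm (i)} Let $J$ be the number of $(x_1,\dots,x_r)\in\GL_n(q)^r$ with $x_i^{a_i}=1$ and $\prod\det x_i=1$. Then
$$|\Hom(\Gamma,\GL_n(q))|=(1+\eta)\,(q-1)\,|\GL_n(q)|^{2\gamma-1}J,\qquad|\eta|\le q^{-\mu n/5}.$$

{\rm (ii)} If $S$ is one of $\GL_n(q)$, $\SL_n(q)$, $\PGL_n(q)$, $\PSL_n(q)$, then
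$$|\Hom(\Gamma,S)|=q^{(\mu+1)n^2+O(1)},$$
where the implied constant depends only on $\Gamma$.

{\rm (iii)} For each such $S$, a uniformly random homomorphism $\Gamma\to S$ is irreducible with probability at least $1-q^{-\mu n/5}$.
\end{theorem}
\begin{proof}
By Lemma \ref{torsion}(i), any unions of classes $X_i\subseteq Y_{a_i}$ satisfy \eqref{hyp}, with
$$K_i=q^{(1-1/a_i)n^2+O(1)},\qquad\delta_i=1/a_i,\qquad\varepsilon=s-\sum1/a_i=\mu .$$
Thus $K|G|^{2\gamma-1}=q^{(\mu+1)n^2+O(1)}$.

(i) Take $X_i=\{x\mid x^{a_i}=1\}$. By Lemma \ref{torsion}(ii) we have $J\ge Kq^{-O(1)}$. Our claim follows from Lemma \ref{main}(i).

(ii) Take for $X_i$ the classes of Lemma \ref{torsion}(ii). Then Lemma \ref{main}(ii) gives at least $q^{(\mu+1)n^2-O(1)}$ homomorphisms to
$\SL_n(q)$. At most $q^{2\gamma+r}$ of them have the same projective image. So the lower bound holds for each $S$.

For the upper bound, lift each homomorphism to a projective tuple. The projective tuples correspond to the solutions for the $r+1$ sets
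$Y_{a_1},\dots,Y_{a_r},Z$. By Theorem \ref{bound}, the set $Z$ satisfies the first condition in \eqref{hyp} with
$K_{r+1}=q$ and $\delta_{r+1}=1$. As $s$ also increases by $1$, we still have $\varepsilon=\mu$. The trivial character shows that $J\le K$.
Hence, by Lemma \ref{main}(i), there are at most $q^{(\mu+1)n^2+O(1)}$ projective tuples.

(iii) Apply Lemma \ref{reducible} to the same $r+1$ sets. It follows that at most
\begin{equation}\label{last}
q^{(\mu+1)n^2-\mu n/4+O(1)}
\end{equation}
projective tuples are reducible. Now compare with (ii).
\end{proof}

\begin{theorem}\label{generation}
Let $\Gamma$ be a cocompact oriented Fuchsian group and let $n$ be large in terms of $\Gamma$. Let $q$ be any prime power, subject
to $q\ge q_0$ if $\Gamma$ is one of the $22$ groups of genus $0$ in \eqref{list}. Then a uniformly random homomorphism from $\Gamma$ to
$\SL_n(q)$, or to $\PSL_n(q)$, is surjective with probability at least $1-q^{-\mu n/5}$.

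With the same bound on the probability, a random homomorphism to $\GL_n(q)$, or to $\PGL_n(q)$, has image containing $\SL_n(q)$,
respectively $\PSL_n(q)$.
\end{theorem}
\begin{proof}
A homomorphism which fails to have the stated property lifts to a projective tuple which is either reducible or bad. By \eqref{last} and Corollary
\ref{bad}, there are at most $q^{(\mu+1)n^2-\mu n/4+O(1)}$ such tuples. We conclude by Theorem \ref{count}(ii).
\end{proof}

\end{document}
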